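\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Rb}{\mathbb R}
\newcommand{\Tb}{\mathbb T}
\newcommand{\Eb}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Ac}{\mathcal A}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\tS}{\widetilde S}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[Gibbs dynamics on the plane]{The cubic Schr\"odinger equation at infinite volume: Gibbs dynamics on the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

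\begin{abstract}
We construct the flow of the defocusing cubic nonlinear Schr\"odinger equation on $\Rb^2$ for data drawn from an infinite volume Gibbs measure, at any strength of the nonlinearity. Almost every datum generates a global solution, and the measure is invariant. The solution is unique among all solutions whose law stays dominated by the measure, and it is the limit of Bourgain's periodic solutions as the period tends to infinity. In the language of wave turbulence, this realizes the scaling law $\gamma=0$ in the continuum for two-dimensional equilibrium data.

The proof uses neither a local well-posedness theory nor a diagrammatic expansion. It has three ingredients: (1) an integration by parts in the high frequencies, which shows that they barely influence any Lipschitz function of the low ones; (2) a bound $O(\log N)$ for the rate at which the equation truncated at frequency $N$ separates two typical data; and (3) a Lipschitz extension argument that combines the two.
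\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Setup and the main result}
This paper is about the Schr\"odinger equation on the whole plane with spatially homogeneous random data. Such data do not decay, and the equation has infinite speed of propagation. We show that in thermal equilibrium the initial value problem nevertheless has a unique global solution.

Fix any $\alpha>0$ and consider
\begin{equation}\label{nls}\tag{NLS}
i\partial_tu=(1-\Delta)u+\alpha\,\Nc(u),\qquad \Nc(u)=\wick{|u|^2u},\qquad x\in\Rb^2.
\end{equation}

\subsubsection{The Gibbs measure}
Let $\mu^0$ be the law of the centered complex Gaussian field on $\Rb^2$ with covariance $(1-\Delta)^{-1}$ and $\Eb\,u(x)u(x')=0$. For an even integer $L$, let $\mu^0_L$ be its analogue on the torus $\Tb^2_L$ of side $L$. We view fields on $\Tb_L^2$ as periodic fields on $\Rb^2$.

Fix a smooth even $\rho\geq0$ with integral $1$ and support in $\{|x|\leq 1/4\}$. Put $\rho_\eps=\eps^{-2}\rho(\cdot/\eps)$ and $u_\eps=\rho_\eps*u$, and let $\sigma_\eps$ be the variance of $u_\eps(0)$ under $\mu^0$ (on the torus, under $\mu_L^0$). The Wick powers $\wick{u^2}$, $\wick{|u|^2}$, $\Nc(u)$ and $\wick{|u|^4}$ are the limits as $\eps\to0$ of
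\[u_\eps^2,\qquad |u_\eps|^2-\sigma_\eps,\qquad (|u_\eps|^2-2\sigma_\eps)u_\eps,\qquad |u_\eps|^4-4\sigma_\eps|u_\eps|^2+2\sigma_\eps^2.\]
The periodic Gibbs measure is the probability measure
\begin{equation}\label{gibbs}\tag{GIB}
\mathrm d\mu_L\propto\exp\bigg(-\frac\alpha2\int_{\Tb_L^2}\wick{|u|^4}\dd x\bigg)\dd\mu_L^0.
\end{equation}
By a \emph{Gibbs measure on $\Rb^2$} we mean any weak limit $\mu$ of $\mu_{L_j}$ along a sequence $L_j\to\infty$. Such limits exist and are translation invariant, and the Wick powers are defined $\mu$-almost surely (Proposition \ref{gibbsprop}). We fix one such $\mu$.

\subsubsection{The main result}
\begin{df}\label{admissible}
An \emph{admissible solution} is a random element $u$ of $C(\Rb;H^{-1}_{\loc})$ with two properties. First, on each bounded time interval the law of $u(t)$ is at most a constant times $\mu$. Second, $u$ almost surely satisfies \eqref{nls} in the sense of distributions.
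\end{df}

\begin{thm}\label{main}
Let $\alpha>0$ and let $\mu=\lim\mu_{L_j}$ be a Gibbs measure on $\Rb^2$. There are measurable maps $\Psi_t$, $t\in\Rb$, defined $\mu$-almost everywhere, such that the following hold.
\begin{enumerate}
\item For $\mu$-almost every $u_0$, the path $t\mapsto\Psi_tu_0$ lies in $C(\Rb;H^{-\eps}_{\loc})$ for all $\eps>0$ and solves \eqref{nls} with data $u_0$. Each $\Psi_t$ preserves $\mu$, and $\Psi_{t+t'}=\Psi_t\Psi_{t'}$ almost everywhere.
\item Every admissible solution satisfies $u(t)=\Psi_tu(0)$ for all $t$, almost surely.
\item Let $u_j$ be solutions of \eqref{nls} on $\Tb^2_{L_j}$, defined on one probability space, with law $\mu_{L_j}$ at every time. If $u_j(0)\to u_0$ in probability in $H^{-1}_{\loc}$, then $u_j(t)\to\Psi_tu_0$ in probability in $C(\Rb;H^{-1}_{\loc})$.
\end{enumerate}
\end{thm}

We add some remarks on the scope of the theorem.
\begin{itemize}
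\item The new content is that the solution is \emph{determined by its initial data}. The existence of some stationary process solving \eqref{nls} follows from compactness and was known \cite{BL22}.
\item There is no smallness condition on $\alpha$. Neither decay of correlations nor uniqueness of the Gibbs measure is used.
\item The proof is quantitative. Up to a fixed positive time, a local observable is determined with error $N^{-1/2}$ by the data at frequencies $\lesssim N$ in a ball of radius $N^{1.02}$, apart from an event of probability $N^{-1}$; see Proposition \ref{detprop}.
\item Stationary solutions $u_j$ as in (3) are provided by \cite{Bou96}, and a coupling of their data by Skorokhod's theorem.
\item The theorem concerns equilibrium data in dimension two. It does not derive the wave kinetic equation, and its uniqueness class is probabilistic.
\end{itemize}

\subsection{Background and literature}
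Wave turbulence theory studies a weakly nonlinear wave equation in a box of size $L$, with coupling $\alpha=L^{-\gamma}$. For the cubic equation in dimension $d\geq3$, Deng and Hani derived the wave kinetic equation for $\gamma=1$ on generic tori \cite{DH21}, then for all $\gamma\in(0,1)$ \cite{DH23}, and then on the whole lifespan of the kinetic solution \cite{DH23b}. The endpoint $\gamma=0$ means that $L\to\infty$ is taken first, with $\alpha$ fixed. On a lattice this limit poses no problem for the dynamics, and it is the setting of the equilibrium theorem of Lukkarinen and Spohn \cite{LS11}. In the continuum it is set aside in \cite[Section 1.3.3]{DH23}, because no solution theory was available for a random field of uniform strength on $\Rb^d$. See \cite{DSS20} for the difficulties with bounded data. Theorem \ref{main} supplies such a theory for $d=2$ and for the Gibbs state, which is the interacting version of the Rayleigh--Jeans spectrum $(1+|k|^2)^{-1}$.

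The invariance of the Gibbs measure on $\Tb^2$ is a theorem of Bourgain \cite{Bou96}, extended to all odd powers by Deng, Nahmod and Yue \cite{DNY24}. In infinite volume, Bourgain \cite{Bou00} treated the cubic equation on the line, and Bringmann and Staffilani \cite{BS25} reached the quintic equation on the line. For KdV on the line with white noise data, Killip, Murphy and Visan \cite{KMV20} used complete integrability. On the plane, the nonlinear wave equation, which has finite speed of propagation, was solved by Oh, Tolomeo, Wang and Zheng \cite{OTWZ22} and by Barashkov and Laarne \cite{BL22}. For \eqref{nls} on the plane, \cite{BL22} gives invariance in a weak sense, without uniqueness; see \cite{OT18} for the corresponding result on compact surfaces. To our knowledge, uniqueness and the convergence of the periodic flows were open in every dimension $d\geq2$, even for short times.

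\subsection{Ingredients of the proof}
Two difficulties are present at once. The field is not a function, so one cannot estimate the difference of two solutions directly. In addition, waves of frequency $N$ bring in information from distance $N$, and at that distance the field has peaks that grow with $N$.

We compare a given solution with the equation truncated at frequency $N$. The first ingredient is that the truncation error is small \emph{when tested against a function of the low frequencies}. Its $L^2$ norm is not small, but its pairing with a test function depending only on the low frequencies gains almost a factor $N^{-1}$. This follows from one integration by parts in the high frequencies. To make the low and high parts independent under $\mu^0$ we split the covariance, as in the renormalization group \cite{Pol84,BG20}.

We can therefore afford an amplification of errors by a small power of $N$, that is, a growth rate $O(\log N)$. The same logarithmic budget governs the one-dimensional results \cite{Bou00,BS25}. In two dimensions the truncated field has maximum of order $\log N$, so Gronwall's inequality gives the rate $(\log N)^2$, which is too large. The second ingredient removes one logarithm by dispersion. We show that on time intervals of length $c/\log N$, multiplication by a typical solution is a small perturbation in the sense of Kato's smoothing theory \cite{Kat66}. For the lowest frequencies this uses the quartic term in \eqref{gibbs}, and for the highest it uses a matrix chaos inequality \cite{HP93}, in the manner of the random operator estimates of \cite{Bou96,DNY24}.

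The resulting Lipschitz bound holds only for pairs of typical data. The third ingredient is to extend the evolved observable from the typical set to the whole space after each time step, without increasing its Lipschitz constant. This step is in the spirit of the estimates of Crippa and De Lellis \cite{CDL08} for flows that are Lipschitz on large sets. Because of it, the truncated equation need not preserve any measure.

\subsection{Future horizons}
With the flow in hand, one can ask for its kinetic limit as $\alpha\to0$. Our proof uses equilibrium through the one-time estimates of Proposition \ref{gibbsprop}. Homogeneous Gaussian data with a general spectrum would require a substitute for these estimates at positive times, which we do not have. In dimension three the truncated field has variance of order $N$, and the stability estimate would need a new idea.

\section{Preparations}
\subsection{Parameters, notations and norms}
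We write $\langle f,g\rangle=\int\bar fg$, $B_r=\{|x|\leq r\}$ and $U(t)=e^{-it(1-\Delta)}$. The norm of $L^p$ of the probability space is $\|\cdot\|_{L^p_\omega}$. For dyadic $K$, $P_{\leq K}$ is a smooth Fourier multiplier with values in $[0,1]$, equal to $1$ on $B_K$ and supported in $B_{2K}$, and $P_K=P_{\leq K}-P_{\leq K/2}$.

Let $N$ be a large dyadic number and set
\[\ell=\log N,\qquad D=N^{1.01},\qquad R=N^{1.02},\qquad h_0=\ell^{-12},\qquad A=C_1\ell.\]
Let $K_1$ and $K_2$ be the dyadic numbers closest to $\ell^{1/2}$ and $\ell^{15}$. The large constants $C_1,C_2$ and the small constant $c$ are chosen in this order and depend only on $\alpha$. Then $N$ is taken large. Implicit constants depend on $\alpha$. In probabilistic statements about an admissible solution, they may also depend on the constant in Definition \ref{admissible}.

Let $\vartheta$ be smooth and radial, equal to $0$ on $B_1$ and to $\pi/2$ outside $B_2$, with values in $[0,\pi/2]$. Let $S$ and $S'$ be the multipliers with symbols $\cos^2\vartheta(k/N)$ and $(\cos\vartheta\sin\vartheta)(k/N)$, so that $(S')^2=S(1-S)$. Put $\tS=P_{\leq2N}$. Define
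\[\|g\|_X=\|\langle x/R\rangle^{-2}g\|_{L^2},\]
and let $X$ be the real Hilbert space of functions with finite norm and Fourier support in $B_{2N}$.

For $|t|\leq1$, nonstationary phase gives
\begin{equation}\label{kernel}
\text{the kernels of $U(t)S$ and $U(t)\tS$ are $O_k(N^2|Nx|^{-k})$ for $|x|\geq100N$ and all $k$.}
\end{equation}
Suppose a weight satisfies $m(x)\lesssim\langle(x-x')/N\rangle^{10^4}m(x')$. Cutting $\Rb^2$ into squares of side $N$, and using $L^2$ boundedness for nearby squares and \eqref{kernel} for the others, we get
\begin{equation}\label{weighted}
\|mU(t)Sg\|_{L^2}+\|mU(t)\tS g\|_{L^2}\lesssim\|mg\|_{L^2},\qquad|t|\leq1.
\end{equation}

We often pass from pointwise to uniform bounds as follows. Let $g$ be a random function with Fourier support in $\{|k|\lesssim K\}$, let $K,R'\geq1$, and let $r\geq16$ satisfy $r\gtrsim\log(KR')$. By Bernstein's inequality and Fubini's theorem,
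\begin{equation}\label{union}
\|\langle x/R'\rangle^{-1/4}g\|_{L^r_\omega L^\infty_x}\lesssim\sup_x\|g(x)\|_{L^r_\omega}.
\end{equation}

\subsection{Properties of the Gibbs measure}
The following facts are essentially classical. Their proof is recalled in Appendix \ref{aux}.

\begin{prop}\label{gibbsprop}
The measures $\mu_L$ are tight, and any limit $\mu$ has the following properties.
\begin{enumerate}
\item There is $q<\infty$ such that $\Eb_\mu F\lesssim\|F\|_{L^q(\mu^0)}$ whenever $F\geq0$ depends only on the field in an open unit square. The same holds for $(\mu_L,\mu^0_L)$, uniformly in $L$.
\item For $K\geq2$ we have $\|u_{1/K}(x)\|_{L^{K^2}(\mu)}\lesssim K$.
\item If $f$ is a Schwartz function with $\int f=0$, then $\Eb_\mu e^{2\Re\langle f,u\rangle}\leq\exp\||\nabla|^{-1}f\|_{L^2}^2$.
\item If $f$ is a Schwartz function and $F$ is a smooth cylinder function with polynomially bounded derivatives, then
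\[\Eb_\mu\big[\langle(1-\Delta)f,u\rangle F\big]=\Eb_\mu\Big\langle f,\frac{\delta F}{\delta\bar u}\Big\rangle-\alpha\,\Eb_\mu\big[\langle f,\Nc(u)\rangle F\big].\]
\end{enumerate}
\end{prop}

\begin{cor}\label{wickcor}
Let $Q$ be a Wick monomial of degree $j\leq3$ in $(u,\bar u)$, or its approximation built from $u_\eps$. Let $\Pi_K$ have symbol $\psi(k/K)$, with $\psi$ in a bounded subset of $C_c^\infty$. For $p,K\geq2$ and $R'\geq1$ we have, under $\mu$ and uniformly in $\eps$,
\begin{equation}\label{wickbd}
\begin{aligned}
\|\Pi_KQ(x)\|_{L^p_\omega}&\lesssim(p\log K)^{j/2},\\
\|\langle x/R'\rangle^{-1/4}\Pi_KQ\|_{L^p_\omega L^\infty_x}&\lesssim(p+\log KR')^j.
\end{aligned}
\end{equation}
\end{cor}
\begin{proof}
The kernel of $(1-\Delta)^{-1}$ has a logarithmic singularity. Hence, under $\mu^0$, the pairing of $Q$ with an $L^1$ normalized bump of scale $1/K$ has variance $\lesssim(\log K)^j$. Split the kernel of $\Pi_K$ into rapidly decreasing pieces supported in balls of radius $1/5$. Proposition \ref{gibbsprop} (1) and Gaussian hypercontractivity, applied to each piece, give the first bound. The second follows from \eqref{union}.
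\end{proof}

\subsection{The ansatz}
Let $u$ have law $\mu$, and let $Z$ be independent of $u$ with law $\mu^0$. We define the low and high parts of $u$ by
\begin{equation}\label{split}
y=Su+S'Z\in X,\qquad z=u-y.
\end{equation}
If $u$ had law $\mu^0$, then $y$ and $z$ would be independent, with covariances $S(1-\Delta)^{-1}$ and $(1-S)(1-\Delta)^{-1}$. Let $\sigma\lesssim\ell$ be the variance that $y(0)$ would have in that case, and put $\Nc_N(y)=(|y|^2-2\sigma)y$.

For an admissible solution $u(t)$ we take $Z$ independent of the whole solution and define $y(t)=Su(t)+S'U(t)Z$. Then
\begin{equation}\label{yeq}
i\partial_ty=(1-\Delta)y+\alpha S\Nc(u).
\end{equation}
By \eqref{wickbd} the right hand side is locally integrable in time with values in $X$. Since $U(t)Z$ has law $\mu^0$, the law of $(u(t),y(t))$ is bounded by a constant times the law of the pair $(u,y)$ in \eqref{split}.

We next cut off the nonlinearity at height $A$. Fix a smooth $\theta$ with $\theta(r)=r$ for $r\leq1$ and $\theta$ constant for $r\geq2$, and put
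\[n(a)=\big(A^2\theta(|a|^2/A^2)-2\sigma\big)a,\qquad\widetilde a=\min(|a|,A),\qquad a\in\mathbb C.\]
Then
\begin{equation}\label{nlip}
|n(a)-n(a')|\lesssim(\widetilde a^2+\widetilde a'^2+\ell)\,|a-a'|\lesssim A^2|a-a'|.
\end{equation}
By \eqref{wickbd} with $j=1$, the value of $y$ at a point is sub-Gaussian with variance $O(\ell)$. We fix $C_1$ so large that
\begin{equation}\label{saturation}
\big\|\,\|\Nc_N(y)-n(y)\|_X\big\|_{L^{30}_\omega}\leq N^{-100}.
\end{equation}

Let $\Phi_t$ be the flow on $X$ of the truncated equation
\begin{equation}\label{trunc}
i\partial_ty=(1-\Delta)y+\alpha S\,n(y).
\end{equation}
Its vector field is globally Lipschitz and Gateaux differentiable on $X$, and so is $\Phi_t$. By \eqref{weighted}, \eqref{nlip} and Gronwall's inequality, the Lipschitz constant of $\Phi_t$ is $\lesssim e^{CA^2t}$ for $0\leq t\leq1$. We take $c$ so small that
\begin{equation}\label{crude}
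\|\Phi_ty-\Phi_ty'\|_X\lesssim N^{0.01}\|y-y'\|_X,\qquad0\leq t\leq c/\ell.
\end{equation}

\subsection{The main estimates}
In the next three statements $u(t)$ is an admissible solution and $t_1\in[0,1]$.

\begin{prop}[Consistency]\label{consprop}
If $F:X\to\Rb$ is $1$-Lipschitz and $0\leq t\leq c/\ell$, then
\[\big\|F(y(t_1+t))-F(\Phi_ty(t_1))\big\|_{L^{30}_\omega}\lesssim N^{-0.95}.\]
\end{prop}

\begin{prop}[Stability]\label{stabprop}
For $0<h\leq c/\ell$ there is a nonempty closed set $\Gc\subset X$, which does not depend on the solution, such that:
\begin{enumerate}
\item $\Pb(y(t_1)\notin\Gc)\lesssim N^{-2}$;
\item for all $y,y'\in\Gc$ and $0<r\leq R-D$,
\[\|\Phi_hy-\Phi_hy'\|_{L^2(B_r)}\leq2\|y-y'\|_{L^2(B_{r+D})}+N^{-10}.\]
\end{enumerate}
\end{prop}

\begin{prop}[Determination by the data]\label{detprop}
Let $0<t\leq c/4$, and let $\varphi\in C_c^\infty(\Rb^2)$ with $\|\varphi\|_{L^2}\leq1$. For large $N$ there is a function $F_N:X\to\Rb$, which does not depend on the solution and is $N^{1/5}$-Lipschitz for the seminorm of $L^2(B_R)$, such that
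\[\Pb\big(|\Re\langle\varphi,u(t)\rangle-F_N(y(0))|>N^{-1/2}\big)\lesssim N^{-1}.\]
\end{prop}

Proposition \ref{consprop} is proved in Section \ref{ibpsec}. The two parts of Proposition \ref{stabprop} are proved in Sections \ref{stabsec} and \ref{probsec}. Section \ref{endsec} contains the proofs of Proposition \ref{detprop} and Theorem \ref{main}.

\section{Integration by parts in the high frequencies}\label{ibpsec}
In the following lemma $N\geq2$ is any dyadic number, and $(u,y)$ is the corresponding pair \eqref{split}.

\begin{lem}\label{ibplem}
Let $R'\geq1$ and $p\geq2$. Let $w$ be a measurable function of $y$ whose values are functions with Fourier support in $B_{1000N}$ and with $\|\langle x/R'\rangle^2w\|_{L^2}\leq1$. Then
\[\big\|\langle w,\Nc(u)-\Nc_N(y)\rangle\big\|_{L^p_\omega}\lesssim(p+\log NR')^{10}\,(N^{-1}+R'N^{-2}).\]
\end{lem}
\begin{proof}
We may take $p$ even and consider only the real part. Put $y_\eps=\rho_\eps*y$ and $z_\eps=\rho_\eps*z$. Wick monomials in these fields are formed with the covariances they would have if $u$ had law $\mu^0$. It suffices to bound, uniformly in $\eps$,
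\[\xi=\Re\big\langle w,\ \wick{|u_\eps|^2u_\eps}-\wick{|y_\eps|^2y_\eps}\big\rangle.\]
Substitute $u_\eps=y_\eps+z_\eps$ and write $g^+=g$, $g^-=\bar g$. Then $\xi$ is a linear combination of terms $\int w^\pm\,\wick{z_\eps Q}$ and their conjugates, where $Q$ is a Wick monomial of degree two in $y_\eps^\pm,z_\eps^\pm$.

\emph{Step 1: the identity.} We have $z=(1-S)u-S'Z$. Integrate by parts in $u$ using Proposition \ref{gibbsprop} (4), and in $Z$ using the Gaussian formula. The derivatives that fall on $y$ cancel, because $(1-S)S-(S')^2=0$. With $\Gamma=\rho_\eps*(1-S)(1-\Delta)^{-1}$ we obtain
\begin{equation}\label{ibp}
\Eb[z_\eps(x)F]=\Eb\Big[\Gamma\frac{\delta F}{\delta\bar u}(x)\Big]-\alpha\,\Eb\big[(\Gamma\Nc(u))(x)\,F\big],
\end{equation}
where $F$ is a function of $(u,y)$ and the derivative is taken at fixed $y$. No derivative in $y$ occurs. By density, \eqref{ibp} therefore holds when $F$ is a bounded measurable function of $y$ times a polynomial in point values of $u_\eps^\pm$ and $y_\eps^\pm$.

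We apply this to $F=w^\pm(x)Q(x)\xi^{p-1}$, using Fubini's theorem for the integrals in $\xi$. The term in which the derivative falls on $Q(x)$ is the one removed by the Wick ordering of $z_\eps Q$. Moreover $\delta\xi/\delta\bar u$ is a sum of terms $\rho_\eps*(w^\pm Q')$ with $Q'$ of degree two. Hence
\[\Eb\,\xi^p\lesssim p\,\Eb[\xi^{p-2}a^2]+\Eb[|\xi|^{p-1}b],\]
where, with maxima over the signs and over the Wick monomials $Q$ of degree two,
\[a=\max\big\|(1-S)^{1/2}(1-\Delta)^{-1/2}(w^\pm Q)\big\|_{L^2},\qquad b=\max\Big|\int w^\pm Q\;\Gamma\Nc(u)\Big|.\]
By H\"older's inequality, $\|\xi\|_{L^p_\omega}\lesssim\sqrt p\,\|a\|_{L^p_\omega}+\|b\|_{L^p_\omega}$.

\emph{Step 2: the estimates.} The symbol of $1-S$ vanishes on $B_N$, so only dyadic frequencies $K\geq N$ occur in $a$ and $b$. In the piece of frequency $K$ we may replace $Q$ by $P_{\leq CK}Q$, because of the Fourier support of $w$.

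Each $Q$ is a linear combination of a quadratic Wick monomial in $u_\eps^\pm$, products $y_\eps^\pm u_\eps^\pm$ and $y_\eps^\pm y_\eps^\pm$, and a constant of size $O(\log N)$. In $P_{\leq CK}(y_\eps^\pm u_\eps^\pm)$ only frequencies $\lesssim K$ of $u_\eps$ appear. So \eqref{wickbd} gives
\begin{align*}
\|\langle x/R'\rangle^{-1/2}P_{\leq CK}Q\|_{L^{2p}_\omega L^\infty_x}&\lesssim(p+\log KR')^2,\\
\|\langle x/R'\rangle^{-1/4}P_K\Gamma\Nc(u)\|_{L^{2p}_\omega L^\infty_x}&\lesssim K^{-2}(p+\log KR')^3.
\end{align*}
We also have $\|\langle x/R'\rangle^{1/2}w\|_{L^2}\leq1$ and $\|\langle x/R'\rangle^{3/4}w\|_{L^1}\lesssim R'$. Therefore
\[\|a\|_{L^p_\omega}\lesssim\sum_{K\geq N}K^{-1}(p+\log KR')^2,\qquad\|b\|_{L^p_\omega}\lesssim R'\sum_{K\geq N}K^{-2}(p+\log KR')^5.\]
This proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{consprop}]
A Lipschitz function on a Hilbert space is a uniform limit of $C^1$ functions with the same Lipschitz constant \cite{LL86}. We may thus assume $F\in C^1$. The function $r\mapsto F(\Phi_{t-r}y(t_1+r))$ is absolutely continuous on $[0,t]$. By \eqref{yeq} and \eqref{trunc}, its derivative is
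\[\mathrm D(F\circ\Phi_{t-r})(y)\big[-i\alpha S(\Nc(u)-n(y))\big]=:\Re\langle w,\Nc(u)-n(y)\rangle,\]
where $u$ and $y$ are evaluated at time $t_1+r$.

The point is that $w$ is a function of $y(t_1+r)$ alone. It has Fourier support in $B_{2N}$, and $\|\langle x/R\rangle^2w\|_{L^2}\lesssim N^{0.01}$ by \eqref{weighted} and \eqref{crude}. Lemma \ref{ibplem} and \eqref{saturation} bound the $L^{30}_\omega$ norm of the derivative by $N^{0.01}\ell^{10}N^{-0.98}\leq N^{-0.95}$, up to a constant. We integrate in $r$.
\end{proof}

We record a second consequence of the lemma. From now on we write
\[g^{\mathrm{lo}}=P_{\leq K_1}g,\qquad g^{\mathrm{mid}}=(P_{\leq K_2}-P_{\leq K_1})g,\qquad g^{\mathrm{hi}}=(1-P_{\leq K_2})g.\]

\begin{cor}\label{duhcor}
For $|t|\leq1$ we have $\|U(t)(S\Nc_N(y))^{\mathrm{hi}}\|_{L^\ell_\omega L^\infty(B_R)}\lesssim\ell^{11}$.
\end{cor}
\begin{proof}
By \eqref{union} and translation invariance it suffices to bound the value at $x=0$. This value is a sum of $O(\ell)$ terms $\langle w_K,\Nc_N(y)\rangle$ with $K_2<K\leq2N$, where $w_K$ is a reflected conjugate of the kernel of $U(t)SP_K$. By Plancherel's theorem, $\|\langle x/K\rangle^2w_K\|_{L^2}\lesssim K$.

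Let $y'$ be the field \eqref{split} with $N$ replaced by $N'=K/64$. The Fourier supports show that $\langle w_K,\Nc_{N'}(y')\rangle=0$. Hence
\[\langle w_K,\Nc_N(y)\rangle=\langle w_K,\Nc(u)-\Nc_{N'}(y')\rangle-\langle w_K,\Nc(u)-\Nc_N(y)\rangle.\]
Lemma \ref{ibplem} with $R'=K$ bounds both terms by $O(\ell^{10})$ in $L^\ell_\omega$.
\end{proof}

\section{Stability of the truncated flow}\label{stabsec}
The arguments of this section are deterministic.

\subsection{Kato norms and the good set}
For a time interval $I$ and a function $a(t,x)$, define
\[\Kc_I(a)=\sup_{\|v\|_{L^2}\leq1}\|a\cdot U(t)\tS v\|_{L^2(I\times B_R)}.\]
This seminorm is increasing in $|a|$ and in $I$, and it is invariant under time translations. It satisfies
\begin{equation}\label{katotriv}
\Kc_{I\cup I'}(a)^2\leq\Kc_I(a)^2+\Kc_{I'}(a)^2,\qquad\Kc_I(a)\leq|I|^{1/2}\|a\|_{L^\infty(I\times B_R)}.
\end{equation}
We also have
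\begin{equation}\label{katostr}
\Kc_{[0,1]}(U(t)g)\lesssim\|g\|_X,\qquad g\in X.
\end{equation}
Indeed, for $\tS(\mathbf 1_{B_{2R}}g)$ this follows from the $L^4_{t,x}$ Strichartz estimate applied to both factors, and for the rest of $g$ it follows from \eqref{kernel}.

Fix a Schwartz function $\chi$ with Fourier support in $B_1$ and $|\chi|\geq1$ on $B_1$, and put $\chi_R=\chi(\cdot/R)$. Let $I_0=[0,h_0]$, and let $\square$ range over a tiling of $\Rb^2$ by squares of side $K_2$. For $y\in X$ define $T=T_1+T_2+T_3+T_4$ by
\begin{align*}
T_1(y)&=\ell^{-1/2}\|y^{\mathrm{lo}}\|_{L^\infty(B_R)},&T_2(y)&=\ell^{-0.49}\sup_\square\|\chi_Ry^{\mathrm{mid}}\|_{L^{100}(\square)},\\
T_3(y)&=(h_0\ell)^{-1/2}\Kc_{I_0}(U(t)y^{\mathrm{hi}}),&T_4(y)&=h_0^{1/2}\,\Kc_{I_0}\big(U(t)(Sn(y))^{\mathrm{hi}}\big).
\end{align*}
By Bernstein's inequality, \eqref{katostr} and \eqref{nlip},
\begin{equation}\label{Tlip}
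|T(y)-T(y')|\lesssim\ell^{15}\|y-y'\|_X.
\end{equation}
The set in Proposition \ref{stabprop} is
\begin{equation}\label{goodset}
\Gc=\Big\{y\in X:\ \|y\|_X\leq N^3,\ \sup_{0\leq t\leq h}T(\Phi_ty)\leq C_2+2\Big\}.
\end{equation}
It is closed and contains $0$.

\begin{lem}\label{katolem}
If $y\in\Gc$ and $a(t)=\min(|\Phi_ty|,A)$, then for every interval $I\subset[0,h]$,
\[\Kc_I(a)^2\lesssim C_2^2\,(|I|\ell)^{1/2}.\]
\end{lem}
\begin{proof}
If $|I|\leq h_0$, then $\Kc_I(a)^2\leq A^2|I|\leq(|I|\ell)^{1/2}$ for large $N$. Suppose $|I|\geq h_0$, and write $y_t=\Phi_ty$. Since $|I|\ell\leq1$, the three bounds below suffice.

\emph{Low frequencies.} By \eqref{katotriv}, $\Kc_I(y_t^{\mathrm{lo}})^2\lesssim C_2^2|I|\ell$.

\emph{High frequencies.} Let $I'\subset I$ have length at most $h_0$ and left endpoint $t'$. Duhamel's formula from time $t'$ and Minkowski's inequality give
\[\Kc_{I'}(y_t^{\mathrm{hi}})\leq(h_0\ell)^{1/2}T_3(y_{t'})+\alpha h_0^{1/2}\sup_{r\in I'}T_4(y_r)\lesssim C_2(h_0\ell)^{1/2}.\]
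Adding the squares over $O(|I|/h_0)$ such intervals yields $\Kc_I(y_t^{\mathrm{hi}})^2\lesssim C_2^2|I|\ell$.

\emph{Middle frequencies.} Put $\phi_t=\chi_Ry_t^{\mathrm{mid}}$. We claim that, as operators on $L^2$,
\begin{equation}\label{middisp}
\|\phi_t\,U(t-t')\,\overline{\phi_{t'}}\|\lesssim C_2^2\,\ell^{0.98}|t-t'|^{-0.02}.
\end{equation}
Given this, the $TT^*$ argument and Schur's test in time give $\Kc_I(y_t^{\mathrm{mid}})^2\lesssim C_2^2(|I|\ell)^{0.98}$.

To prove \eqref{middisp}, let $f,g$ be Schwartz functions with Fourier support in $B_{4K_2}$, and let $|\tau|\leq1$. The operator $U(\tau)^*e^{iq\cdot x}U(\tau)$ is a translation by a vector of length $2|\tau q|$ times a phase. Hence $\bar gU(\tau)^*|f|^2U(\tau)g$ moves supports by $O(K_2)$ at most. It follows that
\begin{equation}\label{finiterange}
\|fU(\tau)g\|\lesssim\sup_\square\|fU(\tau)g\mathbf 1_\square\|.
\end{equation}
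Let $\chi_\square=\chi((\cdot-x_\square)/K_2)$, where $x_\square$ is the center of $\square$. Then $|\chi_\square|\geq\mathbf 1_\square$, and $\chi_\square\overline{\phi_{t'}}$ still has Fourier support in $B_{4K_2}$. Applying \eqref{finiterange} once on each side, we bound the left side of \eqref{middisp} by a constant times
\[\sup_{\square,\square'}\|\mathbf 1_{\square'}\phi_t\,U(t-t')\,\chi_\square\overline{\phi_{t'}}\|\lesssim|t-t'|^{-0.02}\sup_{\square,\square'}\|\phi_t\|_{L^{100}(\square')}\|\chi_\square\overline{\phi_{t'}}\|_{L^{100}}.\]
Here we used H\"older's inequality and the dispersive estimate from $L^{p'}$ to $L^p$ with $1/p=0.49$. The bound on $T_2$ now gives \eqref{middisp}.
\end{proof}

\subsection{Proof of Proposition \ref{stabprop} (2)}
Let $y,y'\in\Gc$ and $\delta(t)=\Phi_ty-\Phi_ty'$. Put
\[b^2=\min(|\Phi_ty|,A)^2+\min(|\Phi_ty'|,A)^2+\ell.\]
By \eqref{nlip} there is a function $\Theta(t,x)$ with $|\Theta|\lesssim1$ such that
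\[\delta(t)=U(t)\tS\delta(0)+\int_0^tU(t-t')S\,(\Theta b^2\delta)(t')\dd t'.\]
Let $B=B_{r+D}\subset B_R$ and $b_0=\mathbf 1_Bb$. Let $\delta_0$ solve the localized linear equation
\begin{equation}\label{localized}
\delta_0(t)=U(t)\tS(\mathbf 1_B\delta(0))+\int_0^tU(t-t')S\,(\Theta b_0^2\delta_0)(t')\dd t'.
\end{equation}

\emph{Step 1: the localized equation.} By Lemma \ref{katolem}, $\Kc_I(b_0)^2\lesssim C_2^2(|I|\ell)^{1/2}$ for all $I\subset[0,h]$. Consider, on $L^2([0,h]\times\Rb^2)$, the retarded operator
\[\mathcal Rg(t)=b_0(t)\int_0^tU(t-t')S\,(b_0g)(t')\dd t'.\]
As in \cite{CK01}, we decompose $\{t'<t\}$ into the squares $I^+\times I^-$, where $I^-$ and $I^+$ are the left and right halves of a dyadic subinterval of $[0,h]$. Since $S=\tS S\tS$, the corresponding block of $\mathcal R$ has norm at most $\Kc_{I^+}(b_0)\Kc_{I^-}(b_0)$. Blocks of the same generation have orthogonal domains and orthogonal ranges. Therefore
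\[\|\mathcal R\|\lesssim C_2^2\sum_{j\geq1}(2^{-j}h\ell)^{1/2}\lesssim C_2^2\sqrt c.\]
Multiply \eqref{localized} by $b_0$. If $c$ is small, the term with $\mathcal R$ is absorbed, and
\[\|b_0\delta_0\|_{L^2_{t,x}}\leq2\,\Kc_{[0,h]}(b_0)\|\delta(0)\|_{L^2(B)}.\]
Using \eqref{localized} once more, together with the dual form of the definition of $\Kc$, we get
\begin{equation}\label{factor2}
\|\delta_0(h)\|_{L^2}\leq\big(1+C\,\Kc_{[0,h]}(b_0)^2\big)\|\delta(0)\|_{L^2(B)}\leq2\|\delta(0)\|_{L^2(B)}.
\end{equation}

\emph{Step 2: the exterior.} The difference $e=\delta-\delta_0$ satisfies
\[e(t)=U(t)\tS(\mathbf 1_{B^c}\delta(0))+\int_0^tU(t-t')S\,\big(\Theta b_0^2e+\Theta b^2\mathbf 1_{B^c}\delta\big)(t')\dd t'.\]
Take $m(x)=\langle\operatorname{dist}(x,B_r)/N\rangle^{-10^4}$. On $B^c$ we have $m\lesssim N^{-99}\langle x/R\rangle^{-2}$. By \eqref{crude} and \eqref{goodset}, $\|\delta(t)\|_X\lesssim N^4$. So \eqref{weighted} and Gronwall's inequality give $\|me(h)\|_{L^2}\lesssim A^2e^{CA^2h}N^{-95}\leq N^{-90}$, if $c$ is small. Since $m=1$ on $B_r$, this and \eqref{factor2} prove the claim. \qed

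\section{Probability of the good set}\label{probsec}
\subsection{A Gaussian estimate}
Let $g$ be the centered complex Gaussian field on $\Rb^2$ with spectrum
\[\nu(k)=|k|^{-2}\mathbf 1_{K_2\leq|k|\leq2N}.\]

\begin{lem}\label{gausslem}
We have $\|\Kc_{I_0}(U(t)g)\|_{L^\ell_\omega}\lesssim(h_0\ell)^{1/2}$.
\end{lem}
\begin{proof}
By \eqref{kernel}, functions $v$ supported outside $B_{2R}$ contribute a negligible amount to $\Kc_{I_0}$. So let $v$ be supported in $B_{2R}$ with $\|v\|_{L^2}\leq1$, and write $v_t=U(t)\tS v$ and $g_t=U(t)g$. We have $|g_tv_t|=|\overline{g_t}v_t|$. Let $\Pi$ be the sharp Fourier projection to $B_1$. We estimate $\Pi(\overline{g_t}v_t)$ and $(1-\Pi)(\overline{g_t}v_t)$ separately in $L^2(I_0\times\Rb^2)$.

\emph{Small frequency transfer.} Let $Q_j$, $j\in\mathbb Z^2$, be the unit squares. By Bernstein's inequality on each square and by \eqref{weighted},
\[\|\Pi(\overline{g_t}v_t)\|_{L^2}\lesssim\big\|\,\|\overline{g_t}v_t\|_{L^1(Q_j)}\big\|_{\ell^2_j}\lesssim\sup_j\langle j/R\rangle^{-1}\|g_t\|_{L^2(Q_j)}.\]
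The variable $\|g_t\|_{L^2(Q_j)}$ has mean $O(\ell^{1/2})$. Since $\nu\leq1$, Gaussian concentration shows that its $L^\ell_\omega$ norm is also $O(\ell^{1/2})$. The supremum over $j$ costs a factor $R^{2/\ell}\lesssim1$. So this part contributes $O((h_0\ell)^{1/2})$.

\emph{Large frequency transfer.} Write $\int_{I_0}\|(1-\Pi)(\overline{g_t}v_t)\|_{L^2}^2\dd t=\langle v,\Ac v\rangle$, where $\Ac$ is a random operator on $L^2(B_{2R})$. Its mean satisfies $0\leq\Eb\Ac\leq\Eb|g(0)|^2h_0\lesssim h_0\ell$.

The operator $\Ac-\Eb\Ac$ is a Gaussian chaos of order two. Let $k_1,k_2$ be the frequencies of the two factors $g$, and $p_1,p_2$ those of the two factors $\tS v$. Up to a constant, the coefficient tensor is
\[\boldsymbol\delta(p_1-k_1-p_2+k_2)\,\mathbf 1_{|q|>1}\sqrt{\nu(k_1)\nu(k_2)}\int_{I_0}e^{-it\Omega}\dd t,\]
where $q=p_1-k_1$ and $\Omega=2q\cdot(k_1-k_2)$. All frequencies are $O(N)$, and the time integral is bounded by a constant times $H(\Omega)=h_0/(1+h_0|\Omega|)$.

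The integral of $\nu$ over any line is $O(K_2^{-1})$, and $\nu\leq K_2^{-2}$. Consequently, uniformly in $|q|>1$, in $\beta\in\Rb$ and in $|\zeta|\lesssim N$,
\begin{equation}\label{counting}
\int\nu(k)H(2q\cdot k-\beta)\dd k\lesssim\frac\ell{K_2},\qquad\int\nu(k)H(2|k-\zeta|^2-\beta)\dd k\lesssim\frac\ell{K_2^2}.
\end{equation}
We now bound the four flattenings of the tensor.
\begin{itemize}
\item $(p_1,k_1)\to(p_2,k_2)$. This operator preserves $q$. For fixed $q$, Schur's test with the function $\sqrt\nu$ and the first bound in \eqref{counting} give norm $\lesssim\ell/K_2$.
\item $(p_1,k_2)\to(p_2,k_1)$. This operator preserves $2\zeta=p_1+k_2=p_2+k_1$, and $\Omega=2|k_2-\zeta|^2-2|k_1-\zeta|^2$. The second bound in \eqref{counting} gives norm $\lesssim\ell/K_2^2$.
\item $p_1\to(p_2,k_1,k_2)$. The output determines $p_1$, so the squared norm is at most $\sup_{p_1}\iint\mathbf 1_{|q|>1}\nu(k_1)\nu(k_2)H(\Omega)^2\dd k_1\dd k_2$. Integrating first in $k_2$ bounds this by $O(h_0\ell^2/K_2)$. The flattening $(p_1,k_1,k_2)\to p_2$ is symmetric to this one.
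\end{itemize}
Since $K_2\sim\ell^{15}$ and $h_0=\ell^{-12}$, all four norms are $O(h_0)$. The map $v\mapsto\tS v$ on $L^2(B_{2R})$ has Hilbert--Schmidt norm $O(NR)$, so the coefficient tensor of $\Ac$ has Hilbert--Schmidt norm at most $N^3$. Lemma \ref{ncklem} gives $\|\,\|\Ac-\Eb\Ac\|\,\|_{L^\ell_\omega}\lesssim\ell h_0$, which completes the proof.
\end{proof}

\subsection{The functional $T$ under the Gibbs measure}
\begin{lem}\label{Tlem}
There is $C_2=C_2(\alpha)$ such that the field $y$ in \eqref{split} satisfies $\Pb(T(y)>C_2)\lesssim N^{-12}$.
\end{lem}
\begin{proof}
By Markov's inequality, it is enough to bound each $T_i(y)$ by a constant in $L^\ell_\omega$, up to a term that is $O(N^{-1})$ in $L^{30}_\omega$.

For $T_1$, put $K=\ell^{1/2}$ and write
\[y^{\mathrm{lo}}=P_{\leq K_1}u_{1/K}+P_{\leq K_1}(u-u_{1/K}).\]
At each point the first term is $O(\ell^{1/2})$ in $L^\ell_\omega$, by Proposition \ref{gibbsprop} (2). By Proposition \ref{gibbsprop} (3), the second term is sub-Gaussian with variance at most a constant times
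\[\int_{|k|\leq2K_1}|1-\widehat\rho(k/K)|^2|k|^{-2}\dd k\lesssim1,\]
so it obeys the same bound. Now apply \eqref{union}.

For $T_2$, let $K_1<K\leq K_2$. By Proposition \ref{gibbsprop} (3) and Lemma \ref{talagrand}, we may estimate $\|P_Ky\|_{L^{100}(\square)}$ as if $P_Ky$ were Gaussian with spectrum $K^{-2}\mathbf 1_{|k|\sim K}$. In that case its mean is $O(K_2^{0.02})$. By Bernstein's inequality, its Lipschitz constant as a function of the underlying white noise is $O(K^{-0.02})$. Gaussian concentration then gives
\[\big\|\,\|y^{\mathrm{mid}}\|_{L^{100}(\square)}\big\|_{L^\ell_\omega}\lesssim\sum_{K_1<K\leq K_2}\big(K_2^{0.02}+\ell^{1/2}K^{-0.02}\big)\lesssim\ell^{0.49}.\]
The supremum over $\square$ with the weight $\chi_R$ costs $R^{2/\ell}\lesssim1$.

For $T_3$, note that it is a seminorm of $y^{\mathrm{hi}}$. By Proposition \ref{gibbsprop} (3), $y^{\mathrm{hi}}$ is sub-Gaussian with respect to the field $g$ of Lemma \ref{gausslem}. We apply Lemmas \ref{talagrand} and \ref{gausslem}.

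For $T_4$, we replace $n(y)$ by $\Nc_N(y)$. By \eqref{katostr} and \eqref{saturation}, the error is $O(N^{-100})$ in $L^{30}_\omega$. By Corollary \ref{duhcor}, what remains is $O(h_0\ell^{11})$ in $L^\ell_\omega$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{stabprop} (1)]
Since $\Eb\|y(t_1)\|_X^2\lesssim R^2\ell$, we have $\|y(t_1)\|_X\leq N^3$ outside an event of probability $O(N^{-3})$. When this holds, \eqref{trunc} and \eqref{crude} give $\|\partial_t\Phi_ty(t_1)\|_X\lesssim N^{5.01}$ on $[0,h]$. By \eqref{Tlip}, it is then enough to have $T(\Phi_ty(t_1))\leq C_2+1$ for $t$ in a grid of spacing $N^{-6}$.

Fix $t$ in this grid. By Lemma \ref{Tlem}, $T(y(t_1+t))\leq C_2$ outside probability $O(N^{-12})$. By Proposition \ref{consprop} applied to $T$, and by \eqref{Tlip},
\[\Pb\big(|T(\Phi_ty(t_1))-T(y(t_1+t))|>1\big)\lesssim(\ell^{15}N^{-0.95})^{30}\leq N^{-12}.\]
A union bound over the grid finishes the proof.
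\end{proof}

\section{Lipschitz extension and the end of the proof}\label{endsec}
\subsection{Proof of Proposition \ref{detprop}}
Put $J=\lceil\ell/4\rceil$ and $h=t/J\leq c/\ell$, and let $\Gc$ be the set \eqref{goodset}. For $0\leq j\leq J$ put
\[r_j=(J-j+1)D\leq R,\qquad\Lambda_j=2^{J-j}\leq N^{1/5}.\]
We define functions $F^j:X\to\Rb$ by downward induction, so that $F^j$ is $\Lambda_j$-Lipschitz for the seminorm of $L^2(B_{r_j})$. Start with $F^J(y)=\Re\langle\varphi,y\rangle$, and set
\[F^j(y)=\inf_{y'\in\Gc}\Big\{F^{j+1}(\Phi_hy')+\Lambda_j\|y-y'\|_{L^2(B_{r_j})}\Big\}.\]
For $y,y'\in\Gc$, Proposition \ref{stabprop} (2) gives
\[F^{j+1}(\Phi_hy)\leq F^{j+1}(\Phi_hy')+\Lambda_j\|y-y'\|_{L^2(B_{r_j})}+\Lambda_{j+1}N^{-10}.\]
Hence $F^j$ is finite and has the required Lipschitz bound, and
\begin{equation}\label{extension}
|F^j(y)-F^{j+1}(\Phi_hy)|\leq N^{-9}\qquad\text{for }y\in\Gc.
\end{equation}
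We take $F_N=F^0$. Its construction does not involve the solution.

By Proposition \ref{stabprop} (1), $y(jh)\in\Gc$ for all $j<J$ outside an event of probability $O(JN^{-2})$. In that case \eqref{extension} gives
\[|F^J(y(t))-F^0(y(0))|\leq JN^{-9}+\sum_{j<J}\big|F^{j+1}(y(jh+h))-F^{j+1}(\Phi_hy(jh))\big|.\]
Each $F^{j+1}$ is $2N^{1/5}$-Lipschitz on $X$. By Proposition \ref{consprop}, the sum is $O(JN^{-0.75})$ in $L^{30}_\omega$. Finally,
\[\langle\varphi,u(t)-y(t)\rangle=\langle(1-S)\varphi,u(t)\rangle-\langle S'\varphi,U(t)Z\rangle\]
is $O_\varphi(N^{-100})$ in $L^2_\omega$, because $\varphi$ is smooth. Markov's inequality completes the proof. \qed

\subsection{Proof of Theorem \ref{main}}
\emph{Step 1: pathwise uniqueness.} Let $u$ and $u'$ be admissible solutions on the same probability space, with $u(0)=u'(0)$. Take $Z$ independent of both. The two solutions have the same $y(0)$. So by Proposition \ref{detprop}, $\Re\langle\varphi,u(t)\rangle$ and $\Re\langle\varphi,u'(t)\rangle$ are limits in probability of the same sequence $F_N(y(0))$. Taking countably many $\varphi$ and $t$, and using continuity, we get $u=u'$ on $[0,c/4]$ almost surely.

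Time translates of admissible solutions are admissible, and $c$ depends only on $\alpha$. We can therefore iterate to cover all $t\geq0$. For negative times we use the symmetry $u(t)\mapsto\overline{u(-t)}$, which preserves admissibility.

\emph{Step 2: compactness.} Let $u_j$ be a solution on $\Tb^2_{L_j}$ with law $\mu_{L_j}$ at every time; such solutions exist by \cite{Bou96}. The estimate \eqref{wickbd} holds uniformly for the measures $\mu_L$, by Proposition \ref{gibbsprop} (1). Hence, on every ball, all moments of $\|u_j(t)\|_{H^{-\eps}}$ and $\|\partial_tu_j(t)\|_{H^{-3}}$ are bounded uniformly in $j$ and $t$. By interpolation and Kolmogorov's criterion, $(u_j)$ is tight in $C(\Rb;H^{-\eps}_{\loc})$ for every $\eps>0$.

Let $u$ be a limit in law. Then $u(t)$ has law $\mu$ for each $t$. By Proposition \ref{gibbsprop} (1), for $\varphi\in C_c^\infty$,
\begin{equation}\label{wickconv}
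\big\langle\varphi,\Nc(u)-(|u_\eps|^2-2\sigma_\eps)u_\eps\big\rangle\to0\qquad\text{as }\eps\to0,
\end{equation}
in $L^2(\mu)$, and in $L^2(\mu_L)$ uniformly in $L$. The mollified nonlinearity is continuous on $H^{-1}_{\loc}$, and the periodic Wick constants converge to those of the plane. So we may pass to the limit in the equation, and $u$ is an admissible solution.

\emph{Step 3: the flow.} Take two copies of $u$ that have the same initial data and are conditionally independent given these data. They coincide by Step 1. Hence the conditional law of $u$ given $u(0)$ is a point mass, that is, $u(t)=\Psi_tu(0)$ for a measurable map into path space. Each $\Psi_t$ preserves $\mu$.

If $u'$ is any admissible solution, then $t\mapsto\Psi_tu'(0)$ is admissible as well, and Step 1 gives statement (2). Applying (2) to $t\mapsto\Psi_{t+t'}u_0$ gives the group property. This proves (1).

\emph{Step 4: the thermodynamic limit.} In the setting of (3), $u_0$ has law $\mu$, and the pairs $(u_j,\Psi_{\cdot}u_0)$ are tight by Step 2. Any limit in law is a pair of admissible solutions with the same initial data, so it is supported on the diagonal by Step 1. The distance between $u_j$ and $\Psi_\cdot u_0$ therefore tends to zero in probability. \qed

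\appendix
\section{Auxiliary results}\label{aux}
\subsection{Proof of Proposition \ref{gibbsprop}}
We regard the complex field as a real field with two components. For a unit square $Q$, put $V_Q=\frac\alpha2\int_Q\wick{|u|^4}$. We first show that there is $q_0$ such that
\begin{equation}\label{chess}
\Eb_{\mu_L}F\leq\|Fe^{-V_Q}\|_{L^{q_0}(\mu^0_L)}
\end{equation}
for every $F\geq0$ depending only on the field in $Q$.

Tile $\Tb_L^2$ by $L^2$ translates $Q_j$ of $Q$. The measure $\mu_L$ is reflection positive across the lines of this tiling. The chessboard estimate \cite{FS77,FILS78} states that
\[\Eb_{\mu_L}F\leq\Big(\Eb_{\mu_L}\prod_jF_j\Big)^{1/L^2},\]
where $F_j$ is the copy of $F$ carried to $Q_j$ by reflections. The normalizing constant of \eqref{gibbs} is at least $1$ by Jensen's inequality. So the right side is at most $(\Eb_{\mu^0_L}\prod_jF_je^{-V_{Q_j}})^{1/L^2}$.

We now use the Gaussian H\"older inequality \cite[Theorem 1]{CDP15}. It states that if the covariance of jointly Gaussian vectors $X_j$ is at most $q_0$ times its block diagonal part, then $\Eb\prod G_j(X_j)\leq\prod\|G_j(X_j)\|_{L^{q_0}}$ for $G_j\geq0$. Its hypothesis here reads $\|\sum f_j\|_{H^{-1}}^2\leq q_0\sum\|f_j\|_{H^{-1}}^2$ for $f_j$ supported in $Q_j$. This holds by duality, using smooth cutoffs equal to $1$ near each $Q_j$. This proves \eqref{chess}, which is a form of the checkerboard estimate of \cite{GRS75}.

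Next we follow Nelson's argument. Let $K\geq2$, and let $f$ be either $0$ or $\zeta K\rho_{1/K}$ with $|\zeta|=1$, centered in $Q$. Put $G=2\Re\langle f,u\rangle-V_Q$, and define $G_\eps$ in the same way from $u_\eps$. We have $\wick{|u_\eps|^4}\geq\frac12|u_\eps|^4-6\sigma_\eps^2$ and $\|f\|_{L^{4/3}}^{4/3}\lesssim K^2$. Young's inequality therefore gives
\[G_\eps\leq CK^2+C\log^2(1/\eps).\]
For $\eps\leq K^{-4}$ we have
\[\|G-G_\eps\|_{L^2(\mu_L^0)}\lesssim\eps^{1/4}+\eps\|f\|_{L^2}\lesssim\eps^{1/4},\]
and $G-G_\eps$ is a polynomial chaos of degree four. By hypercontractivity,
\[\mu_L^0\big(G>CK^2+C\log^2(1/\eps)+1\big)\lesssim\exp(-\eps^{-1/8}/C).\]
It follows that $\|e^G\|_{L^{2q_0}(\mu^0_L)}\leq e^{CK^2}$, uniformly in $L$.

With $f=0$, this bound, \eqref{chess} and the Cauchy--Schwarz inequality give (1) for $\mu_L$, with $q=2q_0$. This implies tightness. It also gives (1) for $\mu$, first for bounded continuous cylinder functions and then in general by approximation. With $f\neq0$ we get $\Eb_\mu\exp(2K\Re(\bar\zeta u_{1/K}(x)))\leq e^{CK^2}$. Taking $\zeta\in\{\pm1,\pm i\}$ yields (2).

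Statement (3) is Gaussian domination \cite{FSS76}. That theorem states that on a periodic lattice with an even number of sites in each direction, with nearest neighbor coupling and any single-site potential, $\Eb\exp(2\Re\langle f,u\rangle)\leq\exp\langle f,(-\Delta)^{-1}f\rangle$ for all $f$ of mean zero. The bound passes to $\mu_L$ by the convergence of the lattice approximation \cite{GRS75,Sim74}. It passes to $\mu$ by periodizing $f$ and using Fatou's lemma.

For $\mu_L$ and $f\in C_c^\infty$, statement (4) is Gaussian integration by parts in \eqref{gibbs}. It passes to $\mu$ by \eqref{wickconv}, which uses only (1). It extends to Schwartz functions $f$ by \eqref{wickbd}, which also uses only (1). \qed

\subsection{Two probabilistic inequalities}
The first is Talagrand's comparison theorem. It is the combination of the generic chaining tail bound with the majorizing measure theorem; see \cite[Chapter 2]{Tal21} and \cite[Section 8.6]{Ver18}.

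\begin{lem}\label{talagrand}
Let $g'$ be a random element of a separable real Hilbert space, and let $g$ be a centered Gaussian element. Suppose that $\Eb\,e^{\lambda(g')}\leq\exp(C\,\Eb\,\lambda(g)^2)$ for all continuous linear functionals $\lambda$. Then $\|\,|g'|\,\|_{L^r_\omega}\lesssim_C\|\,|g|\,\|_{L^r_\omega}$ for every continuous seminorm $|\cdot|$ and every $r\geq1$.
\end{lem}

The second is the noncommutative Khintchine inequality for chaoses of order two; see \cite{HP93} and \cite[Section 9.8]{Pis03}. Let $g_i$ be independent standard complex Gaussians, and let $A_{ij}$ be operators on a Hilbert space. The four \emph{flattenings} of $(A_{ij})$ are the block matrices obtained by making each of $i,j$ a row index or a column index.

\begin{lem}\label{ncklem}
Suppose that all four flattenings have operator norm at most $a$, where $a\geq N^{-1}$, and that $\sum\|A_{ij}\|_{\mathrm{HS}}^2\leq N^{10}$. Then
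\[\Big\|\,\Big\|\sum_{i,j}(\overline{g_i}g_j-\delta_{ij})A_{ij}\Big\|\,\Big\|_{L^\ell_\omega}\lesssim\ell\,a.\]
\end{lem}
\begin{proof}
After decoupling, apply the noncommutative Khintchine inequality twice in the Schatten class of exponent $\ell$. Each application costs $O(\sqrt\ell)$. The left side is thus bounded by $O(\ell)$ times the largest Schatten norm of a flattening. By interpolation between the operator and Hilbert--Schmidt norms, this is at most $a^{1-2/\ell}N^{10/\ell}\lesssim a$.
\end{proof}

\end{document}
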